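\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathcal M}
\newcommand{\Y}{\mathcal Y}
\newcommand{\bs}{\mathbf s}
\newcommand{\sF}{\mathsf F}
\newcommand{\sV}{\mathsf V}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hom}{Hom}

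\begin{document}

\title[Stable cohomology of strata]{Stable cohomology of the
Kottwitz--Rapoport and Ekedahl--Oort strata of Hilbert--Siegel moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the low degree $\ell$-adic cohomology of all Kottwitz--Rapoport
and Ekedahl--Oort strata of a Hilbert--Siegel moduli space at an odd
unramified prime. A stratum is acyclic below the depth of its generic Newton
polygon. Below twice that depth, a closed Kottwitz--Rapoport stratum has the
intersection Betti numbers of an affine Schubert variety.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Ever since Oort \cite{Oo} and Goren and Oort \cite{GO} stratified the Siegel
and the Hilbert--Blumenthal moduli spaces in characteristic $p$, a basic
global question has been whether the strata are irreducible. C.-F.~Yu
\cite{Yu} combined the Goren--Oort stratification with Chai's monodromy
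theorem \cite{Ch} to count the components of the Hilbert--Blumenthal spaces
with Iwahori level structure. He expected the non-basic Ekedahl--Oort strata
to be irreducible for all moduli spaces of PEL type. Irreducibility is now
well understood, also for central leaves and Igusa varieties
\cite{CO,vH,vHX,KS}. All of these results compute $H^0$. Over $\C$,
connectedness is only the first case of Borel's stability theorem \cite{Bo},
which says that the cohomology of the moduli space in low degrees is that of
the compact dual, whatever the level. We prove the analogue of Borel's
theorem for each individual stratum in characteristic $p$.

Let $F$ be a totally real field of degree $d$, let $g\ge1$, and put $m=dg$.
Let $p$ be an odd prime unramified in $F$, let $k=\ol\F_p$, and let
$\ell\ne p$ be a prime. Fix an $O_F$-lattice of rank $2g$ with an alternating
form $\psi$ which is perfect at $p$ and satisfies $\psi(ax,y)=\psi(x,ay)$.
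Let $G$ be its group of $O_F$-linear similitudes with multiplier
$c\colon G\to\mathbb G_m$. Fix $n\ge 3$ prime to $p$. These data define a
moduli space over $k$ of $m$-dimensional abelian varieties with an
$O_F$-action, a prime-to-$p$ polarization and a full level-$n$ structure. Its
connected components are permuted transitively by $G(\hat\Z^{(p)})$. We write
\begin{itemize}
\item $h$ for the number of components, and $\M$ for one of them;
\item $\M_I\to\M$ for the space with Iwahori level structure, which
classifies complete $O_F$-stable isotropic flags of subgroup schemes of
$A[p]$.
\end{itemize}
For $F=\Q$ these are the Siegel moduli spaces, and for $g=1$ they are the
spaces studied in \cite{Yu}. The space $\M$ carries the Ekedahl--Oort (EO)
stratification, and $\M_I$ carries the Kottwitz--Rapoport (KR)
stratification. The following is known.

\begin{thm}[\cite{Yu,EG,GY,vH}]\label{thm:known}
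An EO or KR stratum which is not contained in the supersingular locus is
irreducible.
\end{thm}

If $A$ has Newton slopes $\lambda_1,\dots,\lambda_{2m}$, define its
\emph{depth} by
\[ \delta(A)=\sum_{\lambda_i>1/2}\bigl(\lambda_i-\tfrac12\bigr). \]
This is the vertical distance from the midpoint of the Newton polygon to the
supersingular line. It runs from $0$ (supersingular) to $m/2$ (ordinary).
For a stratum $S$, let $\delta(S)$ be the largest depth of a point of $S$,
which is attained at a generic point. The hypothesis of
Theorem~\ref{thm:known} is that $\delta(S)>0$. Our main result is that
\[ H^i(S,\Q_\ell)=0\qquad\text{for } 0<i<\delta(S). \]
We also compute the intersection cohomology of closed KR strata in degrees
below $2\delta(S)$. Neither range can be enlarged in general. The precise
statements are Theorems~\ref{thm:A}--\ref{thm:C}.

When $g=1$, Tian and Xiao \cite{TX1} identified the closed EO strata with
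iterated $\mathbb P^1$-bundles over quaternionic Shimura varieties, which
gives access to their cohomology. No such description is available for
$g\ge2$, and we know of no earlier result of the above kind in positive degree
which covers all strata. The monodromy method works with the finite set of
components and does not see higher cohomology. Point counts alone are not
enough either, because the cohomology of an open stratum is mixed and
eigenvalues of Frobenius can cancel between degrees. Moreover, the closure of
every stratum meets the supersingular locus, where already the number of
components grows with $n$.

We begin with Igusa varieties. Kret and Shin \cite{KS} computed their $H^0$
from the leading term of Shin's trace formula \cite{Sh}. Following their
method, we show that the next term is smaller by a factor $q^{\delta}$.
Deligne--Lusztig reduction carries this estimate over to all KR strata. The
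key point is that deleting one letter from a word in the affine Weyl group
lowers the depth by at most one. We then pass to Demazure resolutions of the
closed strata. Their low degree cohomology is pure, so the point count gives
their Betti numbers, and we show that the boundary strata supply exactly that
many independent classes.

Section~\ref{sec:2} contains the statements. We count points in
Section~\ref{sec:3} and control the cusps in Section~\ref{sec:4}. The main
theorems are proved in Section~\ref{sec:5}. Section~\ref{sec:6} proves the
estimate for Igusa varieties and does not depend on
Sections~\ref{sec:3}--\ref{sec:5}.

\section{Statements and methods}\label{sec:2}

\subsection{}\label{ss:W}
Let $L=W(k)[1/p]$ with Frobenius $\sigma$, and let
$\mathcal I=\Hom(O_F,k)$. The extended affine Weyl group $\wt W$ of $G_L$
consists of the tuples $y=(y_\iota)_{\iota\in\mathcal I}$ of permutations of
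$\Z$ such that
\[ y_\iota(a+2g)=y_\iota(a)+2g,\qquad
   y_\iota(a)+y_\iota(1-a)=1+2g\kappa \]
for an integer $\kappa=\kappa(y)$ independent of $\iota$ and $a$. The
Frobenius permutes the components. The translation $t^\lambda$ is
$a\mapsto a+2g\lambda_{\iota,a}$. The kernel $W_a$ of $\kappa$ is a Coxeter
group. Its simple reflections are indexed by pairs $(\iota,i)$ with
$0\le i\le g$; they act in the component $\iota$ by exchanging $a$ and $a+1$
for all $a\equiv\pm i \pmod{2g}$. Write $l$ for the length, $*$ for the
Demazure product, and $\tau$ for the element $a\mapsto a+g$ of length zero.
Let $\mu$ be the Hodge cocharacter and $\Adm\subset W_a\tau$ the
$\mu$-admissible set.

A point of $\M_I(k)$ gives a periodic self-dual lattice chain $\Lambda$ in the
isocrystal of $A$, stable under $\sF$ and $\sV$. For $y\in\Adm$, the KR
stratum $\M_y$ is the locus where $\inv(\Lambda,\sF\Lambda)=y$. We use the
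local model diagram
\[ \M_I\longleftarrow \wt\M_I\longrightarrow M^{\rm loc} \]
of \cite{RZ,Go}. The left arrow is a torsor under a quotient $\mathcal G$ of
the Iwahori group, and the right arrow is smooth and equivariant. The scheme
$M^{\rm loc}$ is a union of Schubert varieties in the affine flag variety over
$k((t))$. Let $X_y$ be the Schubert variety corresponding to the closure
$\ol\M_y$ of $\M_y$ in $\M_I$. Thus $\M_y$ is smooth of dimension $l(y)$.
(The local model records
$\inv(\Lambda,\sV\Lambda)=\sigma^{-1}(y)^{-1}\tau^2$. Passing between the two
indices reverses words and relabels letters. We index everything by $y$.)

\begin{thm}\label{thm:A}
Let $S$ be a KR stratum of $\M_I$ or an EO stratum of $\M$. Then
$H^i(S,\Q_\ell)=0$ for $0<i<\delta(S)$.
\end{thm}

Write $\delta(y)=\delta(\M_y)$.

\begin{thm}\label{thm:B}
For $y\in\Adm$ and $i<2\delta(y)$ we have
\[ \dim IH^i(\ol\M_y,\Q_\ell)=\dim IH^i(X_y,\Q_\ell). \]
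In particular these numbers vanish for odd $i$ and do not depend on $n$.
\end{thm}

So the local model is also a global model in this range of degrees.

\subsection{Examples}
(1) A stratum of $p$-rank $f$ has $\delta\ge f/2$. The ordinary locus of the
Siegel moduli space is therefore acyclic in degrees below $g/2$. For the
generically ordinary components of $\M_I$, the bound $2\delta=dg$ in
Theorem~\ref{thm:B} is the real rank of $G^{\rm der}$.

(2) Let $F=\Q$ and $g\ge 2$. The locus of $p$-rank $0$ and $a$-number $1$ is
an EO stratum with generic slopes $1/g$ and $(g-1)/g$. It is acyclic in
degrees below $g/2-1$.

(3) In general $\delta(y)$ is given by the combinatorial
formula~\eqref{eq:dstar}.

\subsection{}\label{ss:Y}
Call a word $\bs=(s_1,\dots,s_e)$ in the simple reflections \emph{admissible}
if $y(\bs)=s_1*\dots*s_e*\tau$ lies in $\Adm$. The word need not be reduced.
Put $\delta(\bs)=\delta(y(\bs))$. For $J\subset\{1,\dots,e\}$, let $\bs_J$ be
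the word with the letters in $J$ deleted; it is again admissible. The Demazure
variety of $\bs$ lies in a power of $M^{\rm loc}$, so $\mathcal G$ acts on it.
Pulling it back to $\wt\M_I$ and dividing by $\mathcal G$ gives a projective
morphism $Y=Y(\bs)\to\M_I$ with image $\ol\M_{y(\bs)}$. It inherits the
following properties.
\begin{itemize}
\item $Y$ is smooth of pure dimension $e$. It has normal crossing divisors
$Y_1,\dots,Y_e$ with $Y_J:=\bigcap_{j\in J}Y_j=Y(\bs_J)$. For the empty word
we get $\M_\tau$.
\item If $\bs$ is reduced, then $Y\smallsetminus\bigcup Y_j=\M_{y(\bs)}$.
\item The higher direct images of $\Q_\ell$ on $\M_I$ are constant along KR
strata. The fiber over a point of $\M_{y}(\F_q)$ has $a_{y}(q)$ rational
points, where in the Iwahori--Hecke algebra
\begin{equation}\label{eq:hecke}
(1+T_{s_1})\cdots(1+T_{s_e})\,T_\tau=\sum_y a_y(q)\,T_y .
\end{equation}
\end{itemize}

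\begin{thm}\label{thm:C}
Let $\bs$ be admissible and $i<2\delta(\bs)$. Then the cycle classes $[Y_K]$
with $2|K|=i$ form a basis of $H^i(Y(\bs),\Q_\ell)$.
\end{thm}

\subsection{}
These theorems rest on a point count. In all asymptotic statements, $q$ runs
through the powers of $Q=p^r$, where $r$ is fixed and sufficiently divisible.

\begin{thm}\label{thm:D}
For $y\in\Adm$ we have $|\M_y(\F_q)|=q^{l(y)}+O(q^{\,l(y)-\delta(y)})$.
\end{thm}

We reduce this to a statement about Igusa varieties. Let $B(G,\mu)$ be the set
of $\sigma$-conjugacy classes in $G(L)$ allowed by Mazur's inequality. All of
them occur on $\M$ \cite{VW}. Represent a class by an element $b$ with
$(b\sigma)^r=(r\nu_b)(p)\,\sigma^r$, where $\nu_b$ is the Newton cocharacter.
Let $J_b$ be the $\sigma$-centralizer of $b$ in $G(L)$. Consider objects
$\underline A=(A,\iota,\Q^\times\lambda,\eta)$ up to quasi-isogeny, where
$\eta$ is a rational level-$n$ structure. The perfect Igusa variety $\Ig_b$
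classifies such objects together with an identification of their
$G$-isocrystal with that of $b$ \cite[\S4.3]{CS}. It is defined over $\F_Q$,
has dimension $d_b=\langle2\rho,\nu_b\rangle$, and carries an action of $J_b$.

\begin{thm}\label{thm:E}
Let $b\in B(G,\mu)$ be non-basic, of depth $\delta(b)$. Let
$P^+\triangleleft P$ be compact open subgroups of $J_b$, put $Z=\Ig_b/P^+$,
and let $a\in P/P^+$. Then
\[ |Z(k)^{a\Fr_q}|=|\pi_0(Z)^a|\;q^{d_b}+O(q^{\,d_b-\delta(b)}). \]
\end{thm}

We also use the theorem of Kret and Shin \cite[Theorem A]{KS}, see also
\cite{vHX}. For non-basic $b$ it says that
\begin{equation}\label{eq:KS}
\pi_0(Z)\ \text{ is a torsor under }\
\Q_{>0}\backslash\A_f^\times/c(K^pP^+),
\end{equation}
where $K^p$ is the level-$n$ subgroup, and that $P$ acts on it through $c$.

\section{Proof of Theorem~\ref{thm:D}}\label{sec:3}

\subsection{}
For a periodic permutation $u$ of $\Z$, put
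$r_u(i,j)=|\{a\le i: u(a)>j\}|$. For $u,v\in\wt W$ with
$\kappa(u)=\kappa(v)$, put
\[ \dist(u,v)=\sum_{\iota\in\mathcal I}\ \max_{i,j}\,
   |r_{u_\iota}(i,j)-r_{v_\iota}(i,j)| . \]
The next lemma is a case of the min-plus description of the Demazure product;
see \cite{Pf}.

\begin{lemma}\label{lem:dist}
For a simple reflection $s$, both $u*s$ and $s*u$ are within distance $1$ of
$u$, and their rank functions are at least those of $u$. Demazure
multiplication by a fixed element, on either side, does not increase distances
and preserves inequalities between rank functions.
\end{lemma}

\begin{proof}
Work in the component in which $s$ acts. Passing from $u$ to $u*s$ puts
$u(i),u(i+1)$ in decreasing order for each pair $(i,i+1)$ exchanged by $s$.
Only these rows of $r_u$ change, no two of them are adjacent, and
\[ r_{u*s}(i,j)=\min\{\,r_u(i-1,j)+1,\ r_u(i+1,j)\,\}. \]
This exceeds $r_u(i,j)$ by $0$ or $1$. It is monotone and $1$-Lipschitz in
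$r_u$. Multiplication on the left acts in the same way on columns, and
multiplication by $\tau$ shifts the indices.
\end{proof}

For $y\in W_a\tau$ put $y^{[N]}=y*\sigma(y)*\dots*\sigma^{N-1}(y)$, and define
\begin{equation}\label{eq:dstar}
\delta^*(y)=\limsup_{N}\ \frac1N\sum_{\iota\in\mathcal I}
 r_{y^{[N]}_\iota}(0,gN),
\end{equation}
where $N$ runs through the factorials. We shall see that $\delta^*=\delta$ on
$\Adm$. The idea of reading generic Newton points off Demazure powers is due
to He \cite{He2}.

Recall that $x\in W_a\tau$ is \emph{straight} if $x^{[N]}$ has length $Nl(x)$
for all $N$. Call $y$ \emph{standard} if $y=ux$, where $x$ is straight, $u$
lies in a finite group $W_\Sigma$ generated by a set $\Sigma$ of simple
reflections, $x$ is minimal in $W_\Sigma x$, and
$x\sigma(\Sigma)x^{-1}=\Sigma$. Write $b_x$ for the class of a representative
of $x$. Then $d_{b_x}=l(x)$.

\begin{lemma}\label{lem:dstar}
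Let $y,y'\in W_a\tau$ and let $s$ be a simple reflection.

{\rm(1)} $|\delta^*(y)-\delta^*(y')|\le\dist(y,y')$, and
$\delta^*(y)\le\delta^*(y*s)\le\delta^*(y)+1$.

{\rm(2)} $\delta^*(s*y)=\delta^*(y*\sigma(s))$.

{\rm(3)} If $y=ux$ is standard, then $\delta^*(y)=\delta(b_x)$.
\end{lemma}

\begin{proof}
(1) Replace the $N$ factors one at a time and apply Lemma~\ref{lem:dist}.

(2) Both $N$-th powers are within distance $1$ of
$y*\sigma(s)*\sigma(y)*\dots*\sigma^{N-1}(y)$.

(3) We have $y^{[N]}\in W_\Sigma x^{[N]}$, so $\dist(y^{[N]},x^{[N]})$ is
bounded. For sufficiently divisible $N$ we have $x^{[N]}=t^{N\lambda}$, where
the $\lambda_{\iota,a}$ with $1\le a\le 2g$ are the slopes of $b_x$. The rank
function of the $\iota$-component of $t^{N\lambda}$ at $(0,gN)$ is
$N\sum_a\max(0,\lambda_{\iota,a}-\frac12)$.
\end{proof}

\subsection{}
For any $y\in W_a\tau$, let $\Y_y$ be the set of isomorphism classes of pairs
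$(\underline A,\Lambda)$. Here $\underline A$ is an object over $k$ up to
quasi-isogeny, and $\Lambda$ is a complete lattice chain in its isocrystal,
self-dual up to a scalar, with $\inv(\Lambda,\sF\Lambda)=y$. Such pairs have
no automorphisms, since $n\ge3$. In terms of affine Deligne--Lusztig
varieties,
\[ \Y_y=\coprod_{b\in B(G,\mu)}\bigl(\Ig_b(k)\times X_y(b)\bigr)/J_b . \]
The Frobenius $\Fr_q$ acts on $\Y_y$ by base change. Let $N_y(q)$ be its
number of fixed points. Call $y$ \emph{bounded} if $X_y(b)\neq\emptyset$
implies $b\in B(G,\mu)$. An admissible $y$ is bounded, and for it
$N_y(q)=h\,|\M_y(\F_q)|$. Hence the next proposition gives
Theorem~\ref{thm:D}, together with the equality $\delta^*=\delta$ on $\Adm$.

\begin{prop}\label{prop:count}
If $y$ is bounded, then
$\delta^*(y)=\max\{\delta(b):X_y(b)\ne\emptyset\}$ and
\[ N_y(q)=h\,q^{l(y)}+O(q^{\,l(y)-\delta^*(y)}). \]
\end{prop}

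\begin{proof}
By He and Nie \cite{HN}, every element can be turned into a standard one by
steps $y\mapsto y'=sy\sigma(s)$ with $l(y')\le l(y)$. We argue by induction on
the length, using the reduction of Deligne and Lusztig \cite{DL,He1}.

If $sy<y$ and $(\underline A,\Lambda)\in\Y_y$, there is a unique chain
$\Lambda'$ with $\inv(\Lambda,\Lambda')=s$ and
$\inv(\Lambda',\sF\Lambda)=sy$. The map $\Lambda\mapsto\Lambda'$ commutes with
$\Fr_q$ and does not change $\underline A$.

\emph{Steps preserving the length.} Suppose that $y'\ne y$ and $l(y')=l(y)$.
After exchanging $y$ and $y'$ if necessary, $y=s*(sy)$ and
$y'=(sy)*\sigma(s)$. Then $\Lambda\mapsto\Lambda'$ is a bijection
$\Y_y\to\Y_{y'}$, and $\delta^*(y)=\delta^*(y')$ by Lemma~\ref{lem:dstar}(2).
So the assertions for $y$ and $y'$ are equivalent.

\emph{Steps lowering the length.} Suppose that $l(y')=l(y)-2$. Then
$\Lambda\mapsto\Lambda'$ maps $X_y(b)$ onto $X_{sy}(b)\sqcup X_{y'}(b)$, so
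$sy$ and $y'$ are bounded. The fibers are projective lines with two points and
one point removed, respectively. Over a fixed point of $\Fr_q$, the Frobenius
acts semilinearly on the line and fixes the removed points. Hence
\[ N_y(q)=(q-1)N_{sy}(q)+q\,N_{y'}(q). \]
Since $sy=(sy)*\sigma(s)=y'*\sigma(s)$, Lemma~\ref{lem:dstar} gives
\[ \delta^*(sy)=\delta^*(y),\qquad
   \delta^*(y)-1\le\delta^*(y')\le\delta^*(y). \]
So both error terms are $O(q^{l(y)-\delta^*(y)})$, and both assertions follow
by induction.

\emph{Standard elements.} Let $y=ux$ be standard and $b=b_x$. Then $b$ is the
only class with $X_y(b)\neq\emptyset$, and $X_y(b)=J_b\times^P X(u)$; see
\cite[proof of Theorem 4.8]{He1} and \cite[\S4.1]{GH}, whose arguments apply
over $L$. Here $P\subset J_b$ is a parahoric subgroup. Its reductive quotient
$\mathbf H$ has Weyl group $W_\Sigma$ and Frobenius
$\Phi=\mathrm{Ad}(b)\sigma$, and $X(u)$ is the classical Deligne--Lusztig
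variety of $(\mathbf H,\Phi)$. The first assertion is
Lemma~\ref{lem:dstar}(3). Let $P^+$ be the kernel of $P\to\mathbf H^\Phi$ and
put $Z=\Ig_b/P^+$. Then
\[ N_y(q)=\frac1{|\mathbf H^\Phi|}\sum_{a\in\mathbf H^\Phi}
   |Z(k)^{a\Fr_q}|\cdot|X(u)^{a\Fr_q}| . \]
If $b$ is basic, then $Z$ is finite and $N_y(q)=O(q^{l(u)})$, as required.
Otherwise Theorem~\ref{thm:E} gives
\[ N_y(q)=q^{l(x)}\,
 \bigl|\bigl((\pi_0(Z)\times X(u))/P\bigr)(\F_q)\bigr|
 +O(q^{\,l(y)-\delta(b)}). \]
Since $G^{\rm der}$ is simply connected, the kernel of $c$ on the parahoric
group scheme is connected. Let $\mathbf H_1\subset\mathbf H$ be its reductive
quotient. Lang's theorem gives $c(P)=\Z_p^\times$ and $c(P^+)=1+p\Z_p$. By
\eqref{eq:KS}, the group $\mathbf H^\Phi$ has $h$ orbits on $\pi_0(Z)$, each
with stabilizer $\mathbf H_1^\Phi$. The Lang map identifies the stack
$[X(u)/\mathbf H_1^\Phi]$ with the quotient of $BuB$ by twisted conjugation
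under a Borel subgroup $B\subset\mathbf H_1$. This has $q^{l(u)}$ points over
$\F_q$, so the main term is $h\,q^{l(y)}$.
\end{proof}

By Lemma~\ref{lem:dist}, deleting a letter of $\bs$ moves $y(\bs)$ by distance
at most $1$. Lemma~\ref{lem:dstar}(1) therefore gives
\begin{equation}\label{eq:lip}
\delta(\bs_J)\ \ge\ \delta(\bs)-|J| .
\end{equation}

\section{Boundary contribution}\label{sec:4}

The varieties $Y(\bs)$ are not proper in general. We show that this is
invisible in degrees below $m$. Let $\M^*$ be the minimal compactification of
$\M$ \cite{La}.

\begin{lemma}\label{lem:bdry}
Let $Z^*\subset\M^*$ be the closure of a component of an EO stratum $S$. Then
$\partial Z=Z^*\smallsetminus\M$ has dimension at most $\dim Z^*-m$. In
particular it is empty if $\dim Z^*<m$.
\end{lemma}

\begin{proof}
The boundary of $\M^*$ is a finite union of finite quotients of moduli spaces
$\M'$ of the same kind, with $g$ replaced by some $g'<g$. We have
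\[ \dim\M-\dim\M'=\tfrac d2\bigl(g(g+1)-g'(g'+1)\bigr)\ge m. \]
A point of $\partial Z$ is the specialization of a point $A$ of $S$ over the
fraction field of a complete discrete valuation ring $R$. We may assume that
$A$ has semi-abelian reduction. Let $B/R$ be the abelian quotient of its
Raynaud extension. The boundary point is given by the special fiber of $B$. So
it lies in the image of the closure of the EO stratum $S'\subset\M'$
containing the generic fiber of $B$.

Over the geometric generic point, $A[p]$ is the product of $B[p]$ and an
ordinary group, compatibly with all structures. The codimension of an EO
stratum is the dimension of the automorphism group of the $p$-torsion with its
structures \cite{We}, and this depends only on the local-local part. So $S$
and $S'$ have the same codimension, and $\dim S'\le\dim S-m$. There are only
finitely many $S'$.
\end{proof}

Fix an admissible word $\bs$ of length $e$, and let
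$f\colon Y=Y(\bs)\to\M$ be the natural projective morphism.

\begin{lemma}\label{lem:lisse}
The image of $f$ is a union of EO strata, and the sheaves $R^if_*\Q_\ell$ are
lisse on every EO stratum.
\end{lemma}

\begin{proof}
The KR type $y$ depends only on $A[p]$ with its flag. Indeed, for
$1\le a\le2g$ we have $a\le y_\iota(a)\le a+2g$. The values
$y_\iota(a)\le 2g$ are read off from the position of $\sF$ modulo $p$ with
respect to the flag, and the others from that of $\sV$.

Let $S$ be an EO stratum. The scheme $T$ of isomorphisms from a fixed model of
the $p$-torsion to $A[p]$ is faithfully flat over $S$ \cite{We}. Up to
nilpotents, $\M_I\times_\M T$ is the product of $T$ with a fixed variety,
compatibly with the KR strata. Since the direct images of $\Q_\ell$ on $\M_I$
are constant along KR strata, the sheaves $R^if_*\Q_\ell$ become lisse on $T$.
Both assertions follow.
\end{proof}

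\begin{prop}\label{prop:pure}
{\rm(1)} If $e<m$, then $Y$ is proper.

{\rm(2)} The group $H^j_c(Y,\Q_\ell)$ is pure of weight $j$ for $j>2e-m$.
\end{prop}

\begin{proof}
Part (1) is immediate from the two lemmas. For (2) we use the decomposition
theorem \cite{BBD}. The perverse sheaf ${}^pH^a(Rf_*\Q_\ell)$ is pure of
weight $a$. After a finite extension of the ground field it is a sum of
sheaves $\mathcal P$ with geometrically irreducible strict support $Z$. By
Lemma~\ref{lem:lisse}, $Z$ is the closure of a component of an EO stratum. Put
$z=\dim Z$. The fiber of $f$ over the generic point of $Z$ has dimension at
most $e-z$, and it has cohomology in degree $a-z$. Hence $a\le 2e-z$.

Let $\mathcal P^*$ be the intermediate extension of $\mathcal P$ to $\M^*$.
Its restriction to $\partial Z$ lies in perverse degrees $\le-1$. By
Lemma~\ref{lem:bdry}, $H^t(\partial Z,\mathcal P^*)=0$ for $t\ge z-m$. So for
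$t>z-m$ we have $H^t_c(\M,\mathcal P)=H^t(\M^*,\mathcal P^*)$, which is pure
of weight $t+a$. The contribution of $\mathcal P$ to $H^j_c(Y)$ has $t=j-a$,
and $j>2e-m$ implies $t>z-m$.
\end{proof}

\section{Proof of Theorems~\ref{thm:A}, \ref{thm:B} and \ref{thm:C}}
\label{sec:5}

Keep the word $\bs$ and the variety $Y$. Write $\delta=\delta(\bs)$, and note
that $2\delta\le m$. We omit Tate twists.

\begin{lemma}\label{lem:fiber}
For every $y$ occurring in \eqref{eq:hecke} we have
$a_y(q)\,q^{\,l(y)-\delta(y)}=O(q^{\,e-\delta})$.
\end{lemma}

\begin{proof}
We claim that $(1+T_{s_1})\cdots(1+T_{s_j})$ is a sum of terms $q^aT_u$ with
\[ \dist(u,\ s_1*\dots*s_j)\le j-a-l(u). \]
The product $T_u(1+T_s)$ equals $T_{us}+T_u$ if $us>u$, and $qT_u+qT_{us}$ if
$us<u$. In both cases the first term has index $u*s$, and the right hand side
of the claim is unchanged for it. The index of the second term is within
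distance $1$ of $u*s$, and the right hand side increases by $1$ for it. So the
claim follows by induction from Lemma~\ref{lem:dist}. By
Lemma~\ref{lem:dstar}(1), every term $q^aT_y$ in \eqref{eq:hecke} then has
$\delta-\delta(y)\le e-a-l(y)$.
\end{proof}

The next proposition is a variant, for Demazure resolutions, of the
computation of tautological rings in \cite{EG,WZ}.

\begin{prop}\label{prop:indep}
For $a<m$, the classes $[Y_K]$ with $|K|=a$ are linearly independent in
$H^{2a}(Y,\Q_\ell)$.
\end{prop}

\begin{proof}
Put $x_j=[Y_j]$. A point of the Demazure variety is a sequence of self-dual
lattice chains $\Lambda^0,\dots,\Lambda^e$. Consecutive chains differ at most
in the members moved by one simple reflection, and $Y_j$ is the locus where
$\Lambda^{j-1}=\Lambda^j$. The graded pieces of $\Lambda^j$ are line bundles
on $Y$. Their Chern classes define a linear map $\gamma_j$ from the rational
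character space of the diagonal torus of $G^{\rm der}$ to $H^2(Y,\Q_\ell)$.
The divisor $Y_j$ is the locus where two line subbundles of a rank two bundle
agree. So, for a root $\alpha_j$ with reflection $\bar s_j$,
\begin{equation}\label{eq:r1}
\gamma_j(\chi)=\gamma_{j-1}(\bar s_j\chi)
 +\langle\chi,\alpha_j^\vee\rangle\,x_j,
\end{equation}
and $\gamma_j$ and $\gamma_{j-1}$ agree on $Y_j$.

One end of the sequence corresponds to the de Rham chain $\Lambda$. Up to a
shift of indices, the other end is given by the Hodge filtrations
$\omega_i=\sV\Lambda_i/p\Lambda_i$. Its graded pieces have the classes
\[ c_1(\Lambda_i/\Lambda_{i+1})+c_1(\omega_i)-c_1(\omega_{i+1}) \]
in each component $\iota$. On the perfection of $Y$, which has the same
cohomology, this is also the class of $\sV\Lambda_i/\sV\Lambda_{i+1}$. The
operator $\sV$ identifies that bundle with a Frobenius twist of a graded piece
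of $\Lambda$. Therefore
\begin{equation}\label{eq:r2}
\gamma_e=p^{\pm1}\,\gamma_0\circ\vartheta
\end{equation}
for a signed permutation $\vartheta$ of the coordinates.

For $w$ in the finite Weyl group, $w-p^{\pm1}\vartheta$ is invertible, since
$w^{-1}\vartheta$ has finite order. So if we replace the $x_j$ by variables
$\xi_j$, the equations \eqref{eq:r1} and \eqref{eq:r2} have a unique solution
$\Gamma_0,\dots,\Gamma_e$ with values in linear forms in $\xi$, and
$\gamma_j=\Gamma_j(x)$. Put $\eta_j=\xi_j-\Gamma_{j-1}(\alpha_j)$. Then
$\Gamma_j(\chi)-\Gamma_{j-1}(\chi)=\langle\chi,\alpha_j^\vee\rangle\eta_j$, so
$\eta_j(x)$ restricts to zero on $Y_j$.

For every $J$, the forms $\eta_j$ ($j\in J$) and $\xi_j$ ($j\notin J$) are a
basis of the space of linear forms. Indeed, at a common zero each $\Gamma_j$
equals $\Gamma_{j-1}$ or $\Gamma_{j-1}\circ\bar s_j$. Then \eqref{eq:r2}
forces all $\Gamma_j$ to vanish, and \eqref{eq:r1} forces $\xi=0$.

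It follows that $R=\Q_\ell[\xi]/(\xi_1\eta_1,\dots,\xi_e\eta_e)$ is an
Artinian complete intersection. It has dimension $2^e$, and multiplication
$R^a\times R^{e-a}\to R^e$ is a perfect pairing. Write
$\xi_J=\prod_{j\in J}\xi_j$. For $j\in J$, expand $\xi_j$ in the basis above.
This shows that $\xi_j\xi_J$ is a combination of the $\xi_{J\cup\{i\}}$ with
$i\notin J$. So the $\xi_J$ span $R$, and hence form a basis. In the same way
the quotient $R/(\eta_j:j\in J)$ is spanned by the $\xi_K$ with
$K\cap J=\emptyset$.

Let $\Theta$ be a non-zero combination of the $\xi_K$ with $|K|=a$. By duality
there is a set $J$ with $|J|=e-a$ and $\Theta\xi_J=t\,\xi_1\cdots\xi_e$, where
$t\ne0$. Modulo the $\eta_j$ with $j\in J$, the element $\Theta$ is congruent
to a multiple of $\prod_{j\notin J}\xi_j$. Multiplying by $\xi_J$ shows that
the multiple is $t$. Hence $\Theta(x)$ restricts to $t\,[\M_\tau]$ on $Y_J$.
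Now $Y_J$ is proper by Proposition~\ref{prop:pure}(1), and $\M_\tau$ is finite
and non-empty. So $\Theta(x)\ne0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}\label{ss:pfC}
Applying the character $T_y\mapsto q^{l(y)}$ to \eqref{eq:hecke} gives
$\sum a_y(q)q^{l(y)}=(q+1)^e$. By Theorem~\ref{thm:D} and
Lemma~\ref{lem:fiber},
\[ |Y(\F_q)|=\sum_y a_y(q)\,|\M_y(\F_q)|=(q+1)^e+O(q^{\,e-\delta}). \]
By Deligne's theorem, the eigenvalues of Frobenius on $H_c^j(Y)$ for
$j\le2e-2\delta$ have absolute value at most $q^{e-\delta}$. The groups with
$j>2e-2\delta$ are pure by Proposition~\ref{prop:pure}(2), so their
eigenvalues cannot cancel. By Poincar\'e duality, for $i<2\delta$ the
dimension of $H^i(Y)$ is $\binom e{i/2}$ if $i$ is even and $0$ if $i$ is odd.
Proposition~\ref{prop:indep} finishes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:B}}
Let $\bs$ be a reduced word for $y$. By the decomposition theorem,
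$IH_c^j(\ol\M_y)$ is a subquotient of $H^j_c(Y)$. It is therefore pure for
$j>2e-2\delta$, and of weights at most $j$ for all $j$. The trace of Frobenius
on the stalks of the intersection complex along $\M_{y'}$ is the
Kazhdan--Lusztig polynomial $P_{y',y}(q)$ \cite{KL}, which is at most
$a_{y'}(q)$. So the alternating trace on $IH_c^*(\ol\M_y)$ is
\[ \sum_{y'\le y}P_{y',y}(q)\,|\M_{y'}(\F_q)|
 =\sum_{y'\le y}P_{y',y}(q)\,q^{l(y')}+O(q^{\,e-\delta}). \]
The main term is $\sum_a\dim IH^{2a}(X_y)\,q^a$, and $X_y$ has no odd
intersection cohomology. We conclude as in Subsection~\ref{ss:pfC}, using
Poincar\'e duality on both sides. \qed

\subsection{Proof of Theorem~\ref{thm:A}}
First let $S=\M_y$, and let $\bs$ be a reduced word for $y$. Consider the
Gysin spectral sequence
\[ E_1^{-a,b}=\bigoplus_{|J|=a}H^{b-2a}(Y_J)\ \Longrightarrow\
   H^{b-a}(\M_y). \]
Let $\mathcal K$ be the complex with a basis vector $v_{J,K}$ in bidegree
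$(-|J|,2|K|)$ for each pair $J\subset K$, and with differential
$v_{J,K}\mapsto\sum_{j\in J}\pm v_{J\smallsetminus j,K}$. The part belonging
to a fixed $K\ne\emptyset$ is the augmented chain complex of a simplex, so
$\mathcal K$ is exact in positive total degrees. Sending $v_{J,K}$ to the
class of $Y_K$ on $Y_J$ defines a map of complexes $\mathcal K\to E_1$.

Let $0<i<\delta$. The terms of $E_1$ of total degree $i$ are the groups
$H^{i-a}(Y_J)$ with $|J|=a\le i$. By \eqref{eq:lip},
\[ i-a<\delta-a\le2(\delta-a)\le2\delta(\bs_J). \]
So the map is bijective in total degree $i$, by Theorem~\ref{thm:C}. It is
injective in total degree $i+1$ by Proposition~\ref{prop:indep}, since
$i+1<2m$. Hence every cocycle of $E_1$ of degree $i$ comes from a cocycle of
$\mathcal K$, and is a coboundary. Thus $H^i(\M_y)=0$.

Every EO stratum $S$ is the image of a KR stratum $\M_y$ under a finite
\'etale map induced by $\M_I\to\M$ \cite{GHo,SYZ}. Then $\delta(S)=\delta(y)$,
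and $H^i(S)$ injects into $H^i(\M_y)$. \qed

\begin{remark}
(1) The range in Theorem~\ref{thm:B} cannot be enlarged. For $g=1$, the locus
where the subgroup is the kernel of Frobenius is a closed KR stratum. It is
isomorphic to $\M$ and has $2\delta=d$. The dimension of $H^d(\M)$ is
unbounded in $n$, because of Hilbert cusp forms.

(2) Nor can the range in Theorem~\ref{thm:A} be enlarged. Let $g=1$ and $d=2$,
with $p$ inert. The ordinary locus has $\delta=1$. The intersection matrix of
the supersingular curves is singular as soon as a form of parallel weight two
with Hecke eigenvalue $\pm2p$ at $p$ occurs \cite{TX2}. For suitable $n$ such
a form is the base change of an elliptic curve over $\Q$ with good reduction
at $p$ and $a_p=0$. By the Hodge index theorem, a divisor in the kernel of the
matrix is numerically trivial on a smooth compactification, hence torsion over
$k$. So the ordinary locus has a non-constant unit, and its $H^1$ is not zero.

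(3) The proof uses weights. It gives no information on torsion coefficients.
\end{remark}

\section{Weights in the cohomology of Igusa varieties}\label{sec:6}

In this section we prove Theorem~\ref{thm:E}. The plan is that of Kret and
Shin \cite{KS}, who show that the endoscopic terms, the parabolic terms and
the infinite-dimensional representations are of lower order than the main
term. We need the size of the saving, and we show that each of the three saves
$q^{\delta(b)}$, up to $q^\varepsilon$. Write $\nu=\nu_b$, $\delta=\delta(b)$,
$q=Q^j$ and $z=(r\nu)(p)$. We take $r$ even.

\subsection{}\label{ss:shin}
For a reductive group $H$ and a rational cocharacter $\nu'$, put
$\rho_H(\nu')=\frac14\sum_\alpha|\langle\alpha,\nu'\rangle|$, summed over all
roots of $H$. Thus $d_b=2\rho_G(\nu)$. Suppose that $r\nu'$ is a cocharacter
defined over $\Q_p$, with centralizer $M'$, and put $z'=(r\nu')(p)$. A
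\emph{$\nu'$-sequence} is a sequence of functions on $H(\Q_p)$ of the form
\[ f_j=\sum_t c_t\,\mathbf 1_{Uz'^jm_tU}. \]
Here the sum is finite. The constants $c_t$, the elements $m_t\in M'(\Q_p)$
and the compact open subgroup $U$ do not depend on $j$, and $U$ has an Iwahori
factorization with respect to $M'$. For large $j$ the volume of each double
coset is a constant times $q^{2\rho_H(\nu')}$.

The Frobenius $\Fr_Q$ acts on $\Ig_b$ as the central element $z^{\pm1}$ of
$J_b$. The sign depends on conventions and affects none of the estimates. So
$|Z(k)^{a\Fr_q}|$ is the trace on $H_c^*(\Ig_b)$ of the $j$-th central
translate of a fixed test function. Shin's stable trace formula
\cite[Theorem 7.2]{Sh}, in the form used in \cite[\S\S1.4, 3, 7]{KS}, says
that for large $j$
\begin{equation}\label{eq:shin}
|Z(k)^{a\Fr_q}|=\sum_H\iota(G,H)\,ST^H_e(h^{H,p}\,h^H_{p,j}\,h^H_\infty).
\end{equation}
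The sum is over a finite set of elliptic endoscopic data, and $ST_e^H$ is the
elliptic part of the stable trace formula. We choose $L$-embeddings which are
bounded on the Weil group. The test functions have the following properties.
\begin{itemize}
\item[(a)] $h^{H,p}$ and $h^H_\infty$ do not depend on $j$. The function
$h_\infty^H$ is a finite combination of averaged pseudo-coefficients of
unitary discrete series packets. For $H=G$ it is a multiple of the
Euler--Poincar\'e function $f_{EP}$.
\item[(b)] $h^H_{p,j}$ is a finite sum of terms
$\zeta^jq^{\rho_G(\nu)-\rho_H(\nu')}f_j$. Here $|\zeta|=1$, the cocharacter
$\nu'$ of $H$ corresponds to a Weyl conjugate of $\nu$, and $f_j$ is a
$\nu'$-sequence.
\end{itemize}
Let us explain how (b) follows from the construction in \cite[\S6]{Sh}. One
first transfers the function on $J_b$ to Levi subgroups $M'$ of $H$. This
commutes with central translation up to a unitary character. One then
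multiplies by a quotient of square roots of modulus characters, which gives
the power of $q$. Finally one passes from $M'$ to $H$ by
\cite[Lemma 3.9]{Sh}. Up to orbital integrals, the result is characterized by
its traces, which are traces on Jacquet modules. By Casselman's theorem
\cite{Ca}, for large $j$ this last step takes the characteristic function of
$(U\cap M')z'^jm_t(U\cap M')$ to a fixed multiple of $\mathbf 1_{Uz'^jm_tU}$.

\subsection{}
Let $H$ be a connected reductive group over $\Q$, with maximal split central
torus $A_H$. Call a semisimple $\gamma\in H(\Q)$ \emph{$\R$-elliptic} if its
connected centralizer $I$ has a maximal torus over $\R$ which is compact
modulo $A_H$. Let $v(\gamma)$ be the inverse of the volume modulo $A_H(\R)^0$
of the inner form of $I_\R$ which is compact modulo the center. Local measures
are chosen so that their product is the Tamagawa measure. For
$f\in C_c^\infty(H(\A_f))$ put
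\[ E^H(f)=\sum_\gamma v(\gamma)\,O_\gamma(|f|),\qquad
   SE^H(f)=\sum_{\gamma}v(\gamma)\sum_{\gamma'}O_{\gamma'}(|f|). \]
In $E^H$, $\gamma$ runs over the $\R$-elliptic conjugacy classes in $H(\Q)$.
In $SE^H$ it runs over the $\R$-elliptic stable classes, and $\gamma'$ runs
over the $H(\A_f)$-classes stably conjugate to $\gamma$.

\begin{lemma}\label{lem:triv}
If $f$ is right invariant under a fixed compact open subgroup, then $E^H(f)$
and $SE^H(f)$ are $O(\|f\|_1)$.
\end{lemma}

\begin{proof}
Finis and Lapid \cite{FL} prove that, at a fixed level, the sum of the
absolute values of the geometric terms of the trace formula is bounded by a
constant times the sum of the $L^1$-norms of finitely many archimedean
derivatives of the test function. An elliptic semisimple class contributes its
orbital integral times the covolume of its centralizer, and these covolumes
are bounded below. Apply this to $|f|\otimes f_\infty$, where
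$f_\infty\ge|f_{EP}|$ is a fixed smooth function of compact support modulo
$A_H(\R)^0$. For $\R$-elliptic $\gamma$, the number $|O_\gamma(f_{EP})|$ is at
least a constant times $v(\gamma)$ \cite[Theorem 5.1]{Ar}. This proves the
bound for $E^H$.

Now let $(\gamma,\gamma')$ be a pair occurring in $SE^H$. Let $\wt I$ be the
centralizer of $\gamma$ in the simply connected cover $H_{sc}$ of the derived
group, and let $\wt T\subset\wt I_\R$ be an anisotropic maximal torus. The map
\begin{equation}\label{eq:surj}
H^1(\R,\wt T)=X_*(\wt T)/2\ \longrightarrow\
 \pi_1(\wt I)_{\mathrm{Gal}(\ol\Q/\Q)}
\end{equation}
is surjective. By Kottwitz's exact sequence \cite[Proposition 2.6]{Ko}, a
class in $H^1(\A_f,\wt I)$ defining $\gamma'$ therefore comes from
$H^1(\Q,\wt I)$. Twisting by this global class gives a form $H'$ of $H$,
indexed by the finite set $H^1(\Q,H_{sc})$, and an $\R$-elliptic element of
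$H'(\Q)$. Under $H'(\A_f)\simeq H(\A_f)$ this element is conjugate to
$\gamma'$. It has the same value of $v$, and it determines the stable class of
$\gamma$. So $SE^H(f)$ is bounded by a constant times $\sum_{H'}E^{H'}(f)$.
\end{proof}

\begin{lemma}\label{lem:endo}
The terms of \eqref{eq:shin} with $H\ne G$ are $O(q^{\,d_b-\delta})$.
\end{lemma}

\begin{proof}
By (a), the stable orbital integral of $h^H_\infty$ at $\gamma$ vanishes
unless $\gamma$ is $\R$-elliptic, and then it is $O(v(\gamma))$. By (b) and
Lemma~\ref{lem:triv}, the term is bounded by a constant times a sum of numbers
$q^{\rho_G(\nu)+\rho_H(\nu')}$. So we must show that
$\rho_G(\nu)-\rho_H(\nu')\ge\delta$.

The roots of $H$ are the roots $\alpha$ of $G$ with $\alpha^\vee(s)=1$, for a
semisimple element $s\neq1$ of $\hat G_{\rm ad}=\SO_{2g+1}(\C)^d$. The class
of $s$ is stable under the Galois group, which permutes the $d$ factors
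transitively. So every component of $s$ is non-trivial. Fix one factor. Let
$t_1,\dots,t_g$ be the coordinates of $s$ in it, and let $u_1,\dots,u_g$ be
those of $\nu'$ modulo the center. Choose $i_0$ with $t_{i_0}\ne1$.

If $t_i\ne1$, then $2\epsilon_i$ is not a root of $H$. It contributes $|u_i|$
to $\rho_G(\nu)-\rho_H(\nu')$. If $t_i=1$, then neither of
$\epsilon_i\pm\epsilon_{i_0}$ is a root of $H$. Together they contribute
$\frac12(|u_i+u_{i_0}|+|u_i-u_{i_0}|)\ge|u_i|$. The slopes of $b$ are the
numbers $\frac12\pm u_i$, so the sum of the $|u_i|$ over all factors is
$\delta$.
\end{proof}

\subsection{}
It remains to treat $H=G$. Put $f=f^pf_j$, where $f^p$ is fixed and $f_j$ is a
$\nu$-sequence.

\begin{lemma}\label{lem:decay}
Let $\varphi$ be a matrix coefficient between smooth vectors of one of the
following representations of $G(\Q_p)$:
\begin{itemize}
\item[(i)] the component at $p$ of a discrete automorphic representation which
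is cohomological for the trivial coefficient system and is not a character;
\item[(ii)] the representation unitarily induced from the trivial character of
a proper parabolic subgroup defined over $\Q$.
\end{itemize}
Then $\varphi(z^j)=O(q^{-\delta+\varepsilon})$ for every $\varepsilon>0$.
\end{lemma}

\begin{proof}
The restriction to $\prod_{v|p}\Sp_{2g}(F_v)$ is a finite sum of tensor
products of irreducible unitary representations. Every tensor factor is
infinite-dimensional. In case (i) this follows from strong approximation, and
in case (ii) it holds because the parabolic subgroup is proper in every
factor.

For $g\ge2$, Oh's theorem \cite[Theorem 1.1]{Oh}, applied to the long roots,
bounds the coefficients of such a factor at
$\mathrm{diag}(a_1,\dots,a_g,a_g^{-1},\dots,a_1^{-1})$ by a constant times
$\prod_i\max(|a_i|_v,|a_i|_v^{-1})^{-1+\varepsilon}$. For $g=1$ the same bound
holds because the factors are tempered; in case (i) they come from Hilbert
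cusp forms of parallel weight two, and we use \cite{Bl}. Up to the central
element $Q^{1/2}$, the element $z$ is conjugate to a diagonal element with
entries $Q^{\lambda-1/2}$. Each entry at $v$ accounts for $[F_v:\Q_p]$ of the
slopes $\lambda$ of $b$. Taking the product over $v$ gives the result.
\end{proof}

\begin{lemma}\label{lem:main}
There are finitely many constants $c_i$ and $\zeta_i$ with $|\zeta_i|=1$ such
that, for every $\varepsilon>0$,
\[ ST_e^G(f\,f_{EP})=\sum_i c_i\,\zeta_i^{\,j}\,q^{d_b}
   +O(q^{\,d_b-\delta+\varepsilon}). \]
\end{lemma}

\begin{proof}
First, $ST_e^G(ff_{EP})$ equals the elliptic part $T_e^G(ff_{EP})$ of the
ordinary trace formula. By \cite[\S9]{Ko} the difference is a sum of
$\kappa$-orbital integrals with $\kappa\neq1$, and only $\R$-elliptic classes
can contribute. By \cite[Theorem 5.1]{Ar}, the real factor of such an integral
is a multiple of the sum of $\kappa$ over
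$\ker(H^1(\R,T)\to H^1(\R,G))$, where $T$ is an elliptic maximal torus of the
centralizer. Since $H^1(\R,\Sp_{2g})$ is trivial, this kernel is the image of
the group $H^1(\R,\wt T)$. The character $\kappa$ is non-trivial on it by
\eqref{eq:surj}. So the sum is zero.

Next we use Arthur's formula for $L^2$-Lefschetz numbers
\cite[Theorem 6.1]{Ar}. It has the form
\[ \sum_\pi m(\pi)\,\chi(\pi_\infty)\tr\pi_f(f)=T_e^G(f\,f_{EP})
 +\sum_{M\ne G}\ \sum_\gamma c(\gamma)\,v(\gamma)\,\Phi_M(\gamma)\,
 O_\gamma(f_M). \]
On the left, $\pi$ runs over the discrete spectrum, and $\chi(\pi_\infty)$ is
the Euler characteristic of relative Lie algebra cohomology. On the right, $M$
runs over finitely many Levi subgroups, $\gamma$ runs over the $\R$-elliptic
classes of $M(\Q)$, the constants $c(\gamma)$ are bounded, and $f_M$ is the
normalized constant term.

The function $\Phi_M$ is the normalized character of a unitary discrete series
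packet. On each chamber it is a fixed combination of finite-dimensional
characters of $M$ whose central exponents are non-positive there
\cite[\S4]{Ar}. So it is bounded. By Lemma~\ref{lem:triv}, the term of $M$ is
bounded by a constant times
\[ \bigl\|\,|f|_M\bigr\|_1=\int_{G(\A_f)}|f(x)|\,\varphi_M(x)\,dx, \]
where $\varphi_M$ is the spherical coefficient of the representation induced
from the trivial character of $M$. Since $\|f_j\|_1=O(q^{d_b})$, this is
$O(q^{d_b-\delta+\varepsilon})$ by Lemma~\ref{lem:decay}(ii).

The level of $f$ is fixed, so a fixed finite set of representations $\pi$
contributes to the left hand side. Those which are not characters contribute
$O(q^{d_b-\delta+\varepsilon})$, by Lemma~\ref{lem:decay}(i). A character
$\pi$ contributes a constant times $\pi_p(z)^jq^{d_b}$, and $|\pi_p(z)|=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:E}}
The automorphism $a$ has finite order and commutes with Frobenius. By the
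Lefschetz trace formula, $|Z(k)^{a\Fr_q}|=\sum_\alpha c_\alpha\alpha^j$, where
$\alpha$ runs over the distinct eigenvalues of $\Fr_Q$ on $H_c^*(Z)$. By
\eqref{eq:shin} and Lemmas~\ref{lem:endo} and~\ref{lem:main}, we have
$c_\alpha=0$ whenever $Q^{d_b-\delta}<|\alpha|<Q^{d_b}$. By Deligne's theorem,
the eigenvalues with $|\alpha|\ge Q^{d_b}$ are exactly those on
$H_c^{2d_b}(Z)$. As $r$ is sufficiently divisible, every component of $Z$ is
defined over $\F_Q$, so these eigenvalues contribute
$|\pi_0(Z)^a|\,q^{d_b}$. The remaining terms are $O(q^{d_b-\delta})$. \qed

\end{document}
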